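# Empirical risk minimization in time $\tilde O(nd+\min\{n,d\}^{3/2}\sqrt\kappa)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider regularized empirical risk minimization with $n$ samples, $d$ features, smooth convex losses and a separable strongly convex regularizer. Let $m=\min\{n,d\}$, and let $\kappa$ be the average condition number. The method of Tan, Zhang, Ma and Liu has a running time linear in $\kappa$, and accelerated variance reduction takes time $\tilde O(nd+\sqrt{ndm\kappa})$. We obtain $\tilde O(nd+m^{3/2}\sqrt\kappa)$, which improves the second term by the factor $\sqrt{\max\{n,d\}/m}$. This bound was previously known for least squares and for losses whose curvature is bounded above and below by constants.

## 1. Results

Following Tan, Zhang, Ma and Liu [1], consider
$$\min_x\ P(x)=\frac1n\sum_{i=1}^n\phi_i(a_i^\top x)+g(x),\qquad g(x)=\sum_{j=1}^d g_j(x_j).$$
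All functions are closed, proper and convex, and constraints are absorbed into the $g_j$. Let $A$ have rows $a_i$. The duality gap is
$$\mathcal G(x,y)=P(x)+\frac1n\sum_i\phi_i^*(y_i)+g^*(-A^\top y/n).$$
When each $\phi_i$ is $(1/\gamma)$-smooth and $g$ is $\mu$-strongly convex, put
$$\kappa=\frac{\|A\|_F^2}{n\mu\gamma},\qquad m=\min\{n,d\}.$$
The row and column condition numbers $\kappa_r,\kappa_c$ used in [1] are both at least $\kappa$.

We count real arithmetic operations. Values and proximal maps of $\phi_i$, $g_j$ and their conjugates cost $O(1)$, as do derivatives of those that are smooth. In the theorems, $\tilde O$ hides polylogarithmic factors in $n,d,\kappa,1/\delta$ and doubly logarithmic factors in the accuracy.

### Previous results

| Method | Losses | Time, up to logarithms |
|---|---|---|
| SPD1-VR [1, Theorem 3] | smooth | $nd+\max\{d\kappa_r,n\kappa_c\}$ |
| Accelerated methods [2–4], on the better of primal and dual | smooth | $nd+\sqrt{ndm\kappa}$ |
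| Agarwal et al. [5] | quadratic | $nd+m^{3/2}\sqrt\kappa$ |
| **This paper** | **smooth** | $nd+m^{3/2}\sqrt\kappa$ |

Agarwal et al. also treat losses with $1/M\le\phi_i''\le M$, at a cost polynomial in $M$. They leave more general ERM to future work. Their condition fails for the logistic, Huber and squared hinge losses.

Other known improvements use additional structure: numerical sparsity [6], symmetry and growth conditions on the losses [7], or the hard-margin objective [8].

Interior-point methods depend only logarithmically on $\kappa$ but have larger dimension terms. For $n\ge d$, they solve ERM in roughly the time of $n\times n$ matrix multiplication [9] or in time $\tilde O(nd+d^6\sqrt n)$ [10]. They solve linear programs in time $\tilde O(nd+d^{5/2})$ [11]. Our second term is below $m^{5/2}$ whenever $\kappa<m^2$.

### New results

**Theorem 1.** Let each $\phi_i$ be $(1/\gamma)$-smooth and let $g$ be $\mu$-strongly convex. Given a pair with finite gap $\mathcal G_0\ge2\varepsilon$, a randomized algorithm returns, with probability $1-\delta$, a pair with gap at most $\varepsilon$ in time
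$$\tilde O\big((nd+m^{3/2}\sqrt\kappa)\log(\mathcal G_0/\varepsilon)\big).$$

The time is nearly linear for $\kappa\le\max\{n,d\}^2/m$. The bounds of [2–4] give this for $\kappa\le\max\{n,d\}$. For example, take $d=n^{1.4}$ and $\kappa=n^{1.8}$. The bound of [1] is at least $n^{3.2}$, that of [2–4] is $n^{2.6}$, and ours is the input size $n^{2.4}$.

Theorem 1 follows from the next statement, which does not need separability.

**Theorem 2.** Let $n\ge d$ and $F(x)=\sum_{i=1}^n\phi_i(b_i^\top x)+g(x)$. Suppose the $\phi_i$ are convex and $1$-smooth, and $g$ is closed and $1$-strongly convex, with value and proximal map computable in time $O(d)$. Put $\kappa=\sum_i\|b_i\|^2$. Given $x_0$ and $\Gamma\ge\max\{F(x_0)-F^*,2\varepsilon\}$, one can find $x$ with $F(x)-F^*\le\varepsilon$, with probability $1-\delta$, in time $\tilde O((nd+d^{3/2}\sqrt\kappa)\log(\Gamma/\varepsilon))$.

**Corollary 3.** Let each $\phi_i$ be $L$-Lipschitz, $\|a_i\|\le R$, and $\|x\|\le D$ on $\operatorname{dom}g$. Put $K=LDR/\varepsilon$. With probability $1-\delta$, gap $\varepsilon$ can be reached in time $\tilde O(nd+m^{3/2}K)$, where logarithms of $K$ are also hidden.

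This is the setting of [1, Theorem 1], whose bound is at least $dK^2$. Accelerated methods give $\tilde O(nd+\sqrt{ndm}\,K)$.

Our results concern total running time, and our iterations do not cost $O(1)$. The logarithmic factors are large, and there is no gain when $n\asymp d$. The oracle lower bound of [12] does not apply, because we use the matrix explicitly.

### Approach and credit

We simulate Hamiltonian dynamics for about $\sqrt{\kappa/d}$ steps. The energy argument for progress is adapted from Wang et al. [13].

To avoid reading all rows at each step, we remove each loss's curvature near its current argument and replace it by an unbiased sample of $\tilde O(d)$ rows. A row is updated only when its argument has moved far. We detect such rows by sketching, as in interior-point methods [14]. We also use CountSketch with bit testing [15], proximal SVRG [16], and random anchor resets as in loopless SVRG [17].

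The main difficulty is that accelerated trajectories oscillate, which could force many updates. The new ingredient is a weak Bregman damping at every dyadic time scale. It preserves acceleration, and the energy it dissipates pays for all updates and queries.

## 2. Reduction to explicit losses

Write $D_f(x,y)=f(x)-f(y)-\langle\nabla f(y),x-y\rangle$. For an integer $\Lambda\ge10$, set
$$c=\frac1{20\Lambda},\qquad V=4\Lambda^2,\qquad\theta=\frac c{24V},\qquad B=\frac{2V}\theta,\qquad M=8V .$$
In the next proposition and its proof, $\tilde O$ hides a factor $\Lambda^{O(1)}$ with an absolute exponent.

**Proposition 4.** Let $H=f+g$, with $g$ as in Theorem 2 and
$$f(x)=\sum_{i=1}^Nf_i(b_i^\top x),\qquad f_i''=\ell_i^{-2},\qquad \ell_i(u)=s_i+\theta\operatorname{dist}(u,I_i).$$
Here the $f_i$, the numbers $s_i>0$ and the compact intervals $I_i$ are given explicitly. Put $\kappa'=\sum_i\|b_i\|^2/s_i^2$. Suppose $H(x_0)-H^*\le\Gamma$ and $N,d,\kappa',\Gamma\le2^\Lambda$.

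There is an algorithm that, with probability at least $0.99$, coincides with an ideal process having

- expected error $\mathbb E[H(x)-H^*]=\tilde O(N+d+\sqrt{d\kappa'})$, and
- expected time $\tilde O\big(d(\Gamma+N+d+\sqrt{d\kappa'})\big)$.

The ideal process is the algorithm with sketches that never fail. Sections 3–6 prove the proposition.

### Proof of Theorem 2

It suffices to reduce the error bound from $\Gamma$ to $0.9\Gamma$, with probability at least $1/2$, in time $\tilde O(nd+d^{3/2}\sqrt\kappa)$. We then amplify by repeating and keeping the best point, and iterate.

**Normalization.** Replacing $F(x)$ by $F(\tau x)/\tau^2$ preserves the hypotheses and $\kappa$. We may therefore assume
$$\Gamma=\Lambda^{C_1}(n+\sqrt{d\kappa}),\qquad\Lambda=\lceil C_2\log(2+n+\kappa)\rceil .$$
We choose the absolute constant $C_1$ large, and then $C_2$ large.

Translate so that $x_0=0$, and move affine terms into $g$ so that $\phi_i(0)=\phi_i'(0)=0$. Split each loss at $0$ into two one-sided losses, replacing $b_i$ by $-b_i$ in one of them. We now have $2n$ losses that vanish on $(-\infty,0]$.

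**Dyadic interpolation.** For each such loss $\phi$, define $\hat\phi=0$ on $(-\infty,0]$ and
$$\hat\phi'(2^k)=\phi'(2^{k+1}),\qquad 0\le k\le\Lambda .$$
Interpolate $\hat\phi'$ linearly between $0,1,2,4,\dots,2^\Lambda$, and keep it constant afterwards. Then $0\le\hat\phi''\le2$. Also $\hat\phi'(u)\le\phi'(4u)$ for $u\ge1$, and $\phi'\le\hat\phi'$ on $[1,2^\Lambda]$. Hence
$$\hat\phi(u)\le1+\tfrac14\phi(4u)\ \text{ for all }u,\qquad \phi(u)\le\hat\phi(u)+\tfrac12\ \text{ for }u\le2^\Lambda. \tag{1}$$

**Adding tails.** The function $\hat\phi$ is a sum of at most $\Lambda+1$ functions $\psi$ with $\psi''=\alpha\mathbf 1_J$, where $0<\alpha\le2$ and $J\subseteq[0,2^\Lambda]$ is an interval. For each one, choose $s$ and $I$ as follows.

- If $\theta|J|\sqrt\alpha\ge2$, let $s=\alpha^{-1/2}$ and obtain $I$ by shortening $J$ by $s/\theta$ at each end.
- Otherwise let $s=2/(\theta\alpha|J|)$ and let $I$ be the midpoint of $J$.

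In both cases $s^{-2}\le\alpha$. Let $\tilde\psi''=(s+\theta\operatorname{dist}(\cdot,I))^{-2}$, with $\tilde\psi$ matching the value and derivative of $\psi$ at the midpoint. The two functions agree on $I$.

On either side of $I$, the masses of $\psi''$ and $\tilde\psi''$ beyond distance $t$ are, respectively,
$$\Big(\frac1{\theta s}-\alpha t\Big)_+\ \le\ \frac1{\theta(s+\theta t)},$$
with equality at $t=0$. Integrating the difference and using $s\ge\theta$ gives
$$0\le\psi-\tilde\psi\le\theta^{-2}\ln(1+\operatorname{dist}(\cdot,I)).$$
The right side is at most $\Lambda\theta^{-2}$ on $[-2^\Lambda,2^\Lambda]$.

Replacing every $\psi$ by $\tilde\psi$ gives a function $H$ as in Proposition 4, with $N\le2n(\Lambda+1)$ and $\kappa'\le4(\Lambda+1)\kappa$. For large $C_2$, the numbers $N,d,\kappa',2\Gamma$ and $10\sqrt{\kappa\Gamma}$ are at most $2^\Lambda$.

**Progress.** Let $x_F$ minimize $F$. By (1) and convexity of $g$,
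$$H(0)\le F^*+\Gamma,\qquad H(x_F/4)\le F^*+\tfrac34\Gamma+2n\le F^*+0.76\,\Gamma .$$
On the ball $\|x\|\le10\sqrt\Gamma$ we have
$$F\le H+n+N\Lambda\theta^{-2}\le H+0.01\,\Gamma .$$
Since $\|x_F\|\le\sqrt{2\Gamma}$, strong convexity gives $F\ge F^*+30\Gamma$ on the boundary of this ball. Thus the convex set $\{H\le F^*+\Gamma\}$, which contains $0$, lies inside the ball. In particular $H(0)-H^*\le2\Gamma$.

Apply Proposition 4, stopping at ten times its expected time bound. For large $C_1$, its expected error is at most $\Gamma/100$. By Markov's inequality, with probability at least $0.79$ it returns $x$ with $H(x)\le H^*+0.1\Gamma$. Such a point lies in the ball and has $F(x)\le F^*+0.87\Gamma$. ∎

### Proof of Theorem 1

If $n\ge d$, rescale the primal to the form of Theorem 2. If $d>n$, use the dual
$$\min_y\ \sum_{j=1}^dg_j^*\big(-(A^\top y)_j/n\big)+\frac1n\sum_i\phi_i^*(y_i).$$
Its losses are $(1/\mu)$-smooth and its regularizer is $(\gamma/n)$-strongly convex. In both cases, rescaling gives $\sum\|b_i\|^2=\|A\|_F^2/(n\mu\gamma)$.

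It remains to recover the other variable. In the notation of Theorem 2, put $u_i=b_i^\top x$ and $y_i=\phi_i'(u_i)$, and let stars denote optimal values. By Fenchel duality, the dual error of $y$ is
$$\sum_iD_{\phi_i}(u_i^*,u_i)+D_{g^*}\Big(-\sum_iy_ib_i,\,-\sum_iy_i^*b_i\Big)\le\frac{1+\kappa}2\|u-u^*\|^2\le\kappa(1+\kappa)(F(x)-F^*).$$
So accuracy $\varepsilon/(1+\kappa)^2$ in Theorem 2 suffices. ∎

### Proof of Corollary 3

Add $\gamma y_i^2/2$ to each $\phi_i^*$ and $\mu\|x\|^2/2$ to $g$, where $\gamma=\varepsilon/(2L^2)$ and $\mu=\varepsilon/(2D^2)$. Since $\operatorname{dom}\phi_i^*\subseteq[-L,L]$, gaps change by at most $\varepsilon/2$. The new oracles are computed from the old values and proximal maps.

Now $\kappa\le4K^2$, and the minimizers of the new $g$ and $\phi_i^*$ form a pair with gap at most $2LDR$. Apply Theorem 1 with accuracy $\varepsilon/2$. ∎

## 3. Three tools

Let $\ell:\mathbb R\to(0,\infty)$ be $\theta$-Lipschitz. For $E\subseteq\mathbb R$, define
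$$D^E(u,a)=\int_{E\cap[a,u]}\frac{|u-s|}{\ell(s)^2}\,ds,$$
where $[a,u]$ is the segment between $a$ and $u$. This is the Bregman divergence of a function with second derivative $\mathbf 1_E\ell^{-2}$.

The *hole* with centre $q$ is the interval $[q-\Lambda\ell(q),\,q+\Lambda\ell(q)]$. On it, $\ell/\ell(q)\in[1/2,2]$. Call $E$ *large* if its complement is a union of at most $\Lambda$ holes.

**Lemma 5.** If $E$ is large, then:

(a) $D^{E^c}(u,a)\le\frac c4D^E(u,a)+B$;

(b) $D^E(u,a)\ge1$ whenever $|u-a|\ge M\ell(a)$.

*Proof.* Put $D=D^{\mathbb R}(u,a)$ and $r=\max_{s\in[a,u]}|u-s|/\ell(s)$. Each hole has $\int ds/\ell(s)\le4\Lambda$, so $D^{E^c}\le Vr$. Integrating from the maximizing point to $u$ and using the Lipschitz bound,
$$D\ge\int_0^r\frac{r-t}{(1+\theta t)^2}\,dt=\frac{\theta r-\ln(1+\theta r)}{\theta^2}\ge\frac{r^2}{2(1+\theta r)} .$$
Thus $r\le2\theta D+\sqrt{2D}\le3\theta D+1/\theta$. So $D^{E^c}\le\frac c8(D^E+D^{E^c})+V/\theta$, which gives (a).

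In (b) we have $r\ge M$. Since $\theta M\le1$, we get $D\ge rM/4=2Vr$. Hence $D^E\ge Vr\ge1$. ∎

**Lemma 6.** Let $\mathcal S$ be a family of subsets of a finite set, with $\emptyset\in\mathcal S$. Let the $\xi_\rho$ be independent Bernoulli$(p)$ variables, and let $0<\eta\le1$. Then
$$\mathbb E\max_{S\in\mathcal S}\Big[(1-\eta)|S|-\frac1p\sum_{\rho\in S}\xi_\rho\Big]\le\frac{\ln|\mathcal S|}{\eta p}.$$

*Proof.* We have $\mathbb Ee^{-\eta\xi_\rho}\le e^{-p\eta(1-\eta)}$. So each bracket $X_S$ satisfies $\mathbb Ee^{\eta pX_S}\le1$. Sum over $S$ and apply Jensen's inequality. ∎

We will combine this with the standard fact that $k$ affine functions on $\mathbb R^d$ have at most $(2k+1)^d$ sign patterns.

**Lemma 7.** One can maintain $N'<4^\Lambda$ vectors $w_\rho\in\mathbb R^d$, with initialization time $\tilde O(N'd)$ and replacement time $\tilde O(d)$, so that a query $y$ returns exactly $\{\rho:|w_\rho^\top y|>1\}$ in time
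$$\tilde O(d(1+S)),\qquad S=\sum_\rho\min\{1,(w_\rho^\top y)^2\}.$$
For any fixed sequence of operations, each query violates this guarantee with probability at most $2^{-C\Lambda}$, where $C$ is any desired constant.

*Proof.* Label the vectors by distinct nonzero strings of $b=2\Lambda$ bits. Let $k$ range over the powers of two from $32$ to the first one exceeding $2^{11}bN'$. For each $k$, make $r=O(\Lambda)$ independent repetitions of the following structure. Hash the vectors independently into $k$ buckets, with independent random signs. For each bucket and bit position, store the signed sum of the bucket's vectors whose label has that bit equal to $1$.

For a query $y$, a bucket's *word* records which of its $b$ sums have inner product with $y$ of absolute value above $1/2$. A repetition is *quiet* if it has at most $k/32$ nonzero words. Increase $k$ until at least half the repetitions are quiet. Then read all words as labels and test those candidates exactly.

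*Time.* Use a union bound for the vectors with $|w_\rho^\top y|>1$ and Chebyshev's inequality for the rest. A given bit of a given word is then $1$ with probability at most $4S/k$. If $k\ge2^{11}bS$, Markov's inequality shows that a repetition fails to be quiet with probability at most $1/16$. So the search passes this $k$ with probability at most $2^r16^{-r/2}=2^{-r}$.

*Correctness.* Fix $\rho$ with $|w_\rho^\top y|>1$, and compute the words with $\rho$ omitted. In a quiet repetition, at most $k/32+1\le k/16$ of these are nonzero. They are independent of the bucket of $\rho$. If $\rho$ lands in a bucket whose word without $\rho$ is zero, the true word is its label. So a repetition is quiet and misses $\rho$ with probability at most $1/16$. The search therefore stops at a given $k$ and misses $\rho$ with probability at most $2^{-r}$. Take a union bound over $\rho$ and $k$. ∎

From now on we analyse the ideal process, in which all queries meet this guarantee. Its operations are independent of the hash functions, and we will see that it makes $2^{O(\Lambda)}$ queries in expectation. For large $C$, the real algorithm therefore deviates from it with probability at most $0.01$.

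## 4. A lazily maintained model

The algorithm runs in phases. Fix a phase with starting point $x_0$.

### 4.1 Copies that detect small movements

Let $S_0=[N]$. Form $S_1$ by keeping each index independently with probability $c/4$. For $2\le l\le\Lambda$, form $S_l$ by keeping each index of $S_{l-1}$ independently with probability $1/4$.

The set of *rows* is $\mathcal R=\{(i,l):0\le l\le\Lambda,\ i\in S_l\}$. Row $\rho=(i,l)$ has $b_\rho=b_i$ and $\ell_\rho=2^{-l}\ell_i$, which is $\theta$-Lipschitz. Define
$$\hat f(x)=f(x)+\sum_{l=1}^\Lambda\sum_{i\in S_l}4^lD_{f_i}(b_i^\top x,b_i^\top x_0).$$
Then $\hat f\ge f$ and $\hat f(x_0)=f(x_0)$. Row $\rho$ contributes a loss with second derivative $\ell_\rho^{-2}$.

For a system of sets $E=(E_\rho)$, write $D^E(x,y)=\sum_\rho D^{E_\rho}_\rho(b_\rho^\top x,b_\rho^\top y)$, where $D_\rho$ is defined using $\ell_\rho$. Put
$$r_\rho(x,y)=\frac{|b_\rho^\top(x-y)|}{\ell_\rho(b_\rho^\top y)},\qquad Q(x,y)=\sum_{\rho\in\mathcal R}\min\{1,r_\rho(x,y)^2\}.$$
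If $r_\rho(x,y)\le1$, the values of $\ell_\rho$ at the two points are within a factor $2$. Hence
$$Q(y,x)\le4Q(x,y),\qquad Q(x,z)\le8Q(x,y)+8Q(y,z). \tag{2}$$

**Lemma 8.** Let $\Pi=1+8M^2\Lambda/c$. There is a random variable $Z\ge0$, depending only on the sets $S_l$, such that $\mathbb EZ=\tilde O(d)$ and
$$Q(x,y)\le\Pi\,D^E(x,y)+Z$$
simultaneously for all $x,y$ and all systems $E$ of large sets.

*Proof.* Write $r_i=r_{(i,0)}(x,y)$, and let $n_l=\#\{i\in S_l:2^lr_i\ge M\}$. By Lemma 5(b), $\sum_ln_l\le D^E(x,y)$.

For $k\ge1$ with $l+k\le\Lambda$, let $A_{l,k}=\{i\in S_l:2^{l+k}r_i\ge M\}$. Each $\ell_i$ is a maximum of three affine functions. So membership of $i$ in $A_{l,k}$ is determined by the signs of six affine functions of $(x,y)$. As $(x,y)$ varies, there are thus $e^{O(d\Lambda)}$ possible sets $A_{l,k}$.

Given $S_l$, the set $S_{l+k}$ is a Bernoulli sample of rate at least $c4^{-k}$. Lemma 6 with $\eta=1/2$ gives, uniformly in $x,y$,
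$$4^{-k}|A_{l,k}|\le\frac2c\,n_{l+k}+Z_{l,k},\qquad Z_{l,k}\ge0,\quad\mathbb EZ_{l,k}=O(d\Lambda/c).$$

Consider a row $\rho=(i,l)$ with $r_\rho<M$. If $i$ belongs to some $A_{l,k}$, the least such $k$ gives $r_\rho^2\le4M^24^{-k}$. Otherwise $r_\rho^2\le M^24^{l-\Lambda}$. Therefore
$$Q\le\sum_ln_l+4M^2\sum_{l,k}4^{-k}|A_{l,k}|+M^2\sum_l4^{l-\Lambda}|S_l| .$$
Substitute the previous bound, noting that each value of $l+k$ occurs at most $\Lambda$ times. Finally, $\mathbb E\,4^{l-\Lambda}|S_l|\le N4^{-\Lambda}\le1$. ∎

### 4.2 The stack

Let $T=2^L$ be the least power of two with $T\ge2+\sqrt{\kappa'/d}$. Then $L+1\le\Lambda$.

We keep a stack of levels $j=0,\dots,L$. Level $j$ has an anchor $z_j\in\mathbb R^d$. For each row it has a centre $q_{\rho,j}$ and a large set $E_{\rho,j}$. Put $E_{\rho,-1}=\mathbb R$ and $\omega_j=1+cj\le2$. The sample size $m_0=\tilde O(d)$ is fixed in Lemma 10.

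To **push level $j$ with anchor $z_j$**:

1. If $j=0$, let $W_0=\mathcal R$. Otherwise let
$$W_j=\{\rho:|b_\rho^\top(z_j-z_{j-1})|>\ell_\rho(q_{\rho,j-1})\}.$$
2. For $\rho\in W_j$, set $q_{\rho,j}=b_\rho^\top z_j$, and obtain $E_{\rho,j}$ by deleting the hole with this centre from $E_{\rho,j-1}$. Other rows inherit their centre and set. Write $K_{\rho,j}=E_{\rho,j-1}\setminus E_{\rho,j}$.
3. For $\rho\in W_j$, draw independent $\xi_{\rho,j}\sim\text{Bernoulli}(p_j)$, where $p_j=\min\{1,m_0/|W_j|\}$. Put $\xi_{\rho,j}=0$ for the other rows.

This level contributes the function
$$C_j(x)=c\,D^{E_j}(x,z_j)+\omega_j\sum_{\rho\in W_j}\Big(\frac{\xi_{\rho,j}}{p_j}-1\Big)D_\rho^{K_{\rho,j}}(b_\rho^\top x,b_\rho^\top z_j). \tag{3}$$
The first term is the damping. The second has mean zero at any fixed $x$. Both terms and their gradients vanish at $z_j$. Popping a level undoes its changes.

With levels $0,\dots,j$ present, the *model* is $\Psi=\hat f+\sum_{k\le j}C_k$. By induction on $j$, its loss for row $\rho$ has second derivative, almost everywhere,
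$$\ell_\rho^{-2}\Big(\omega_{j+1}\mathbf 1_{E_{\rho,j}}+\sum_{k\le j}\omega_k\frac{\xi_{\rho,k}}{p_k}\mathbf 1_{K_{\rho,k}}\Big). \tag{4}$$
Thus $\Psi$ is convex and $D_\Psi\ge D^{E_j}$. Integrals of (4) are explicit and take time $\tilde O(1)$.

Let $\sigma=\sum_{\rho,k}\xi_{\rho,k}$ be the number of samples in the stack. Define the *load* of a push to be $|\mathcal R|$ at level $0$, and $4Q(z_j,z_{j-1})$ at level $j\ge1$.

**Lemma 9.** With top level $j$, we can compute $\nabla\Psi(y)$ in time $\tilde O(d(1+\sigma+Q(y,z_j)))$. For every push, $|W_j|$ is at most its load. The push and its later pop take time $\tilde O(d(1+\sigma+\text{load}))$.

*Proof.* By induction on $j$,
$$|b_\rho^\top z_j-q_{\rho,j}|\le j\,\ell_\rho(q_{\rho,j}).$$
In particular $\ell_\rho(b_\rho^\top z_j)\le2\ell_\rho(q_{\rho,j})$.

Store the vectors $b_\rho/\ell_\rho(q_{\rho,j})$ in the structure of Lemma 7. The query $y-z_j$ then has $S\le4Q(y,z_j)$, and it reports at most $S$ rows.

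For an unreported row, the segment from $b_\rho^\top z_j$ to $b_\rho^\top y$ lies in the hole centred at $q_{\rho,j}$, because $j+1\le\Lambda$. If the row is also unsampled at every level, (4) vanishes on this segment. So only reported and sampled rows contribute to $\nabla\Psi(y)-\nabla\Psi(z_j)$.

We store the gradient at the anchor with each level. At level $0$ it is computed directly. A push at a later level needs one query as above, which supplies both $W_j$ and the new gradient, followed by $|W_j|$ replacements. ∎

Set $\zeta=c/(1600\Lambda\Pi)$.

**Lemma 10.** For a suitable $m_0=\tilde O(d)$, every push satisfies
$$C_j(x)\ge\frac c2D^{E_j}(x,z_j)-Y_j\qquad\text{for all }x.$$
Here $0\le Y_j\le2B|W_j|$, and $\mathbb EY_j\le\zeta|W_j|$ conditionally on everything before the sample is drawn.

*Proof.* Put $\psi_\rho(x)=D_\rho^{K_{\rho,j}}(b_\rho^\top x,b_\rho^\top z_j)$ and
$$Y_j=2\sup_x\sum_{\rho\in W_j}(1-\xi_{\rho,j}/p_j)\min\{\psi_\rho(x),B\}.$$
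Clearly $Y_j\le2B|W_j|$, and taking $x=z_j$ shows $Y_j\ge0$.

Since $K_{\rho,j}\subseteq E_{\rho,j}^c$, Lemma 5(a) gives $\sum_\rho(\psi_\rho(x)-B)_+\le\frac c4D^{E_j}(x,z_j)$. Together with (3) and $\omega_j\le2$, this proves the lower bound on $C_j$.

If $p_j=1$, then $Y_j=0$. Otherwise write $\min\{\psi_\rho,B\}=\int_0^B\mathbf 1[\psi_\rho>s]\,ds$. The condition $\psi_\rho(x)>s$ says that $b_\rho^\top x$ lies outside a fixed interval. So for each $s$ there are $e^{O(d\Lambda)}$ possible sets $\{\rho:\psi_\rho(x)>s\}$. Applying Lemma 6 for each $s$ gives
$$\mathbb EY_j\le2B|W_j|\Big(\eta+\frac{O(d\Lambda)}{\eta m_0}\Big).$$
Take $\eta=\zeta/(4B)$ and let $m_0$ be a large constant times $d\Lambda/\eta^2$. ∎

## 5. One phase

Put $h=10/T$ and $\iota=2^{-C_0\Lambda}$, where $C_0$ is a large absolute constant.

> **Phase from $x_0$.** Draw the sets $S_l$. Push levels $0,\dots,L$ with anchor $x_0$, and set $v_0=0$. For $t=0,\dots,T-1$:
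>
> 1. If $t\ge1$, independently draw $j_t\in\{0,\dots,L\}$ with $\Pr(j_t\le j)=2^{j-L}$. Pop all levels $j\ge j_t$ and push them again with anchor $x_t$.
> 2. Let $\Psi_t$ be the current model and $U_t=\Psi_t+g$. Find a point $x_{t+1}$ at which
> $$U_t(x)+\frac{\|x-x_t-hv_t\|^2}{2h^2} \tag{5}$$
> has a subgradient of norm at most $\iota$.
> 3. Set $v_{t+1}=(x_{t+1}-x_t)/h$.
>
> Return $x_t$ for a uniformly random $t\in\{1,\dots,T\}$.

Section 6 implements step 2. Let $x^*$ minimize $H$, and write
$$\Delta_t=H(x_t)-H^*,\qquad R(x)=D_f(x^*,x),\qquad\Phi(x)=H(x)-H^*+\tfrac18R(x).$$
The symbol $\mathcal E$ denotes a deterministic quantity of size $\tilde O(N+Td)$, which may change between occurrences.

If $e$ is the small subgradient in step 2, then $e+(v_t-v_{t+1})/h\in\partial U_t(x_{t+1})$. Strong convexity of $g$ absorbs $e$ at a cost of $\|e\|^2/2\le1/T$. So for all $y$,
$$U_t(y)\ge U_t(x_{t+1})+\frac1h\langle v_t-v_{t+1},y-x_{t+1}\rangle+D_{\Psi_t}(y,x_{t+1})-\frac1T. \tag{6}$$

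### 5.1 Dissipated energy pays for the updates

A *block* $\mathfrak b$ is the lifetime of one pushed level. It has an anchor $z_{\mathfrak b}$, a function $C_{\mathfrak b}$, sets $E_{\mathfrak b}$ and an error $Y_{\mathfrak b}$. Let $e(\mathfrak b)$ be the time at which it is popped, or $T$ if it survives the phase. There are at most $\Lambda T$ blocks.

Let $\mathcal W$ be their total load, and put $Y=1+\sum_{\mathfrak b}Y_{\mathfrak b}$.

**Lemma 11.** For every $t\le T$,
$$\Delta_t+\tfrac12\|v_t\|^2\le\Delta_0+Y. \tag{7}$$
Moreover,
$$\sum_{t<T}D_{\Psi_t}(x_t,x_{t+1})+\frac c2\sum_{\mathfrak b}D^{E_{\mathfrak b}}(x_{e(\mathfrak b)},z_{\mathfrak b})\le\Delta_0+Y, \tag{8}$$
and
$$\mathbb E\mathcal W\le\frac{16\Pi}c\Delta_0+\mathcal E,\qquad\mathbb EY\le\frac{\Delta_0}{100\Lambda}+\mathcal E. \tag{9}$$

*Proof.* Taking $y=x_t$ in (6) gives
$$U_t(x_{t+1})+\tfrac12\|v_{t+1}\|^2+D_{\Psi_t}(x_t,x_{t+1})\le U_t(x_t)+\tfrac12\|v_t\|^2+\frac1T .$$
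A push leaves the model's value at the current point unchanged. A pop subtracts $C_{\mathfrak b}(x_{e(\mathfrak b)})$ from it. Sum over the steps, using $\hat f\ge f$ and $U_0(x_0)=H(x_0)$:
$$\Delta_t+\tfrac12\|v_t\|^2+\sum_{s<t}D_{\Psi_s}(x_s,x_{s+1})+\sum_{\mathfrak b\text{ pushed before }t}C_{\mathfrak b}(x_{\min\{t,e(\mathfrak b)\}})\le\Delta_0+1 .$$
Lemma 10 now gives (7) and (8).

We turn to the loads. The expected number of level-$0$ blocks is at most $2$. A push at level $j\ge1$ has zero load if level $j-1$ is pushed at the same time. Otherwise it occurs at a time $t$ with $j_t=j$, and its load is $4Q(x_t,z_{j-1})$.

The variable $j_t$ is independent of $x_t$ and the preceding stack. Also
$$\Pr(j_t=j)=\Pr(j_t\le j-1),$$
and the event on the right is exactly that the level-$(j-1)$ block ends at time $t$. Consequently
$$\mathbb E\mathcal W\le2(\Lambda+1)N+4\,\mathbb E\sum_{\mathfrak b}Q(x_{e(\mathfrak b)},z_{\mathfrak b})\le\mathcal E+\frac{8\Pi}c(\Delta_0+\mathbb EY),$$
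where the last step uses Lemma 8 and (8).

Lemma 10 gives $\mathbb EY\le1+\zeta\,\mathbb E\mathcal W$. Since $\mathcal W$ is bounded and $8\Pi\zeta/c\le1/2$, rearranging proves (9). ∎

### 5.2 Progress

**Lemma 12.** The output $x$ of a phase satisfies $\mathbb E\Phi(x)\le\frac34\Phi(x_0)+\mathcal E$.

*Proof.* Summation by parts, with $v_0=0$, gives
$$\sum_{t<T}\langle v_t-v_{t+1},x_{t+1}-x^*\rangle=-\langle v_T,x_T-x^*\rangle+h\sum_{t<T}\langle v_t,v_{t+1}\rangle .$$
By strong convexity and (7), the first term on the right is at most $\frac12\|v_T\|^2+\Delta_T\le\Delta_0+Y$. The second is at most
$$h\sum_{t=1}^T\|v_t\|^2\le2h\sum_{t=1}^T(\Delta_0+Y-\Delta_t).$$
Take $y=x^*$ in (6) and average over $t$. Since $hT=10$,
$$\frac1T\sum_{t<T}\Big[U_t(x_{t+1})-U_t(x^*)+D_{\Psi_t}(x^*,x_{t+1})+2\Delta_{t+1}\Big]\le2.1(\Delta_0+Y)+1. \tag{10}$$

Put $\hat R(x)=D_{\hat f}(x^*,x)\ge R(x)$. Lemma 10, formula (4) and Lemma 5(a) give
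$$U_t(x_{t+1})\ge H(x_{t+1})-Y,\qquad D_{\Psi_t}(x^*,x_{t+1})\ge\tfrac12\hat R(x_{t+1})-B|\mathcal R|. \tag{11}$$

It remains to bound $U_t(x^*)$. Since $\Pr(i\in S_l)=c4^{-l}$ for $l\ge1$ and $c\Lambda=0.05$,
$$\mathbb E\hat f(x^*)=f(x^*)+0.05R(x_0),\qquad\mathbb E\hat R(x_0)=1.05R(x_0).$$
Block lifetimes depend only on $j_1,\dots,j_{T-1}$. Condition on this sequence. The sampling term in (3) still has mean zero at the fixed point $x^*$. Writing $z_j(t)$ for the anchors in step $t$, we obtain
$$\mathbb EU_t(x^*)\le H^*+0.05R(x_0)+c\sum_{j=0}^L\mathbb E\hat R(z_j(t)). \tag{12}$$

Fix $j$ and let $\pi=2^{j-L}$. For $1\le s\le t$, the level-$j$ block used in step $t$ was pushed at time $s$ with probability $\pi(1-\pi)^{t-s}$. This event depends only on $j_s,\dots,j_t$, so it is independent of $\hat R(x_s)$. Summing over $t$,
$$\sum_{t<T}\mathbb E\hat R(z_j(t))\le T\,\mathbb E\hat R(x_0)+\sum_{s=1}^T\mathbb E\hat R(x_s). \tag{13}$$

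Combining (9)–(13) yields
$$\frac1T\sum_{t=1}^T\mathbb E\big[3\Delta_t+0.45\hat R(x_t)\big]\le2.11\Delta_0+0.11R(x_0)+\mathcal E .$$
The left side is at least $3\,\mathbb E\Phi(x)$. The right side is at most $\frac94\Phi(x_0)+\mathcal E$. ∎

## 6. Solving a step and completing the proof

The algorithm of Proposition 4 runs $10\Lambda$ phases, each starting at the output of the previous one.

Fix a step $t$, and let $x^+$ be the exact minimizer of (5). By Lemma 10, $Y\le2^{O(\Lambda)}$ always. Inequality (7) also holds if the last step is taken exactly, to $x^+$. So in all $10\Lambda$ phases, strong convexity gives
$$\|x_t-x^*\|,\ \|x^+-x^*\|\le2^{O(\Lambda)}, \tag{14}$$
with constants independent of $C_0$.

Write (5) as $\Psi+G$, where $\Psi=\Psi_t$ and $G$ is $\lambda$-strongly convex with $\lambda=1+h^{-2}$. By (4), $\Psi$ is a sum of convex row functions $\Psi^\rho$ with smoothness constants
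$$\beta_\rho=\frac{2\|b_\rho\|^2}{(\min\ell_\rho)^2}\Big(1+\sum_j\frac{\xi_{\rho,j}}{p_j}\Big).$$
Let $\beta=\sum_\rho\beta_\rho$. Always $\beta\le2^{O(\Lambda)}$. Taking expectations over the samples and then the copies gives $\mathbb E\beta\le2.1(1+\Lambda)\kappa'$. Since $\kappa'h^2\le100d$,
$$\mathbb E[\sigma+\beta/\lambda+Z]=\tilde O(d). \tag{15}$$

We can sample $\rho$ with probability $\beta_\rho/\beta$ in time $\tilde O(1)$. This uses one table built at the start of the phase and one built for the current $\sigma$ samples.

The next bound involves the divergence dissipated in the step, and not the kinetic energy. This is what lets us sum it using (8).

**Lemma 13.** Given the past, step 2 can be performed in expected time
$$\tilde O\big(d\,[1+\sigma+\beta/\lambda+Z+D_\Psi(x_t,x^+)]\big).$$
Moreover, $D_\Psi(x_t,x^+)\le D_\Psi(x_t,x_{t+1})+1$.

*Proof.* Put
$$D(y)=D_\Psi(y,x^+),\quad\Theta(y)=D(y)+\lambda\|y-x^+\|^2,\quad\eta=\frac1{16(\beta+\lambda)},\quad a=1+\eta\lambda .$$

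*One epoch.* Given a snapshot $w$, compute $\nabla\Psi(w)$ by Lemma 9. Start at $y_0=w$. In each iteration, sample $\rho$ as above and set
$$\hat g_k=\nabla\Psi(w)+\frac\beta{\beta_\rho}\big(\nabla\Psi^\rho(y_k)-\nabla\Psi^\rho(w)\big),\qquad y_{k+1}=\operatorname{prox}_{\eta G}(y_k-\eta\hat g_k).$$
The estimator $\hat g_k$ is unbiased for $\nabla\Psi(y_k)$. The standard inequality $\|\nabla\Psi^\rho(y)-\nabla\Psi^\rho(x^+)\|^2\le2\beta_\rho D_{\Psi^\rho}(y,x^+)$ gives
$$\mathbb E\|\hat g_k-\nabla\Psi(x^+)\|^2\le4\beta\big(D(y_k)+D(w)\big).$$
The proximal map is a $1/a$-contraction and sends $x^+-\eta\nabla\Psi(x^+)$ to $x^+$. Also $\langle\nabla\Psi(y)-\nabla\Psi(x^+),y-x^+\rangle\ge D(y)$. Hence, given $y_k$,
$$\begin{aligned}a^2\,\mathbb E\|y_{k+1}-x^+\|^2&\le\|y_k-x^+\|^2-2\eta D(y_k)+\tfrac\eta4\big(D(y_k)+D(w)\big)\\&\le a\|y_k-x^+\|^2-\eta\Theta(y_k)+\tfrac\eta4D(w).\end{aligned}$$
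Multiply by $a^k$ and sum over $0\le k<k_0$. Choose the next snapshot $w'$ to be $y_k$ with probability proportional to $a^k$. Then
$$\mathbb E\Theta(w')\le\tfrac14D(w)+\frac a{a^{k_0}-1}\,\lambda\|w-x^+\|^2 .$$

Start with $w_0=x_t$. By (14), a choice $k_0=O(\Lambda(1+\beta/\lambda))$ makes the coefficient $a/(a^{k_0}-1)$ at most $1/4$. It also makes the whole last term at most $1/4$ when $w=w_0$. The snapshots therefore satisfy
$$\mathbb E\Theta(w_s)\le4^{-s}(D(x_t)+1),\qquad s\ge1. \tag{16}$$

*Stopping.* At each snapshot compute $\tilde w=\operatorname{prox}_{\eta G}(w-\eta\nabla\Psi(w))$. The vector
$$(w-\tilde w)/\eta+\nabla\Psi(\tilde w)-\nabla\Psi(w)$$
is a subgradient of (5) at $\tilde w$, of norm at most $2\|w-\tilde w\|/\eta$. Return $\tilde w$ once this bound is at most $\iota$.

The map $w\mapsto\tilde w$ is nonexpansive and fixes $x^+$, so $\|w-\tilde w\|\le2\|w-x^+\|$. By (14), (16) and Markov's inequality, the test fails at $w_s$ with probability at most $2^{O(\Lambda)}4^{-s}$. So the expected number of epochs is $O(\Lambda)$.

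*Cost.* The top anchor is $x_t$. Epoch $s$ therefore costs $\tilde O(d[1+\sigma+\beta/\lambda+Q(w_s,x_t)])$. By (2), Lemma 8 and $D_\Psi\ge D^{E_L}$,
$$Q(w_s,x_t)\le8\Pi D(w_s)+32\Pi D(x_t)+40Z .$$
Summing over the epochs and using (16) proves the time bound.

Finally, strong convexity gives $\|x_{t+1}-x^+\|\le\iota$. The three-point identity for Bregman divergences then gives
$$D_\Psi(x_t,x^+)\le D_\Psi(x_t,x_{t+1})+\beta\iota\,(\iota+\|x_t-x_{t+1}\|).$$
By (14), the last term is at most $1$ when $C_0$ is large. ∎

**Proof of Proposition 4.** By Lemma 9, (9) and (15), the pushes and pops of a phase take expected time $\tilde O(d(\Delta_0+N+Td))$. By Lemma 13, (8), (9) and (15), its steps satisfy the same bound.

By (7) and (9), a phase that starts with error $\Delta_0$ ends with expected error at most $(1+1/(100\Lambda))\Delta_0+\mathcal E$. Thus each of the $10\Lambda$ phases starts with expected error $O(\Gamma)+\mathcal E$. The total expected time is $\tilde O(d(\Gamma+N+Td))$. This also bounds the expected number of queries by $2^{O(\Lambda)}$, as required after Lemma 7.

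Initially $R(x_0)\le\frac{\kappa'}2\|x_0-x^*\|^2\le\kappa'\Gamma$, so $\Phi(x_0)\le2^{2\Lambda+1}$. By Lemma 12, the final point $x$ satisfies
$$\mathbb E[H(x)-H^*]\le\mathbb E\Phi(x)\le(3/4)^{10\Lambda}\,2^{2\Lambda+1}+4\mathcal E=\tilde O(N+Td).$$
Since $Td=O(d+\sqrt{d\kappa'})$, both bounds follow. ∎
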